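# Solving Laplacian Systems in Linear Time with a Randomized AMLI Cycle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every symmetric diagonally dominant system with $m$ nonzeros can be solved to expected relative error $\varepsilon$ in the energy norm in $O(m\log(1/\varepsilon))$ time, setup included. There is no assumption on the graph or on the weights. The best previous bound was $O(m(\log\log n)^{O(1)}\log(1/\varepsilon))$. The algorithm is an algebraic multilevel iteration (AMLI) cycle whose coarse operators are sampled and never assembled.

## 1. Introduction

The AMLI cycle of Axelsson and Vassilevski [2] turns a uniform two-grid bound into a uniform multilevel bound. Niu, He and Hu [16] showed how to run it with fixed polynomials that need no eigenvalue estimates. To give an optimal solver, this theory needs two hypotheses: the two-grid method must converge uniformly, and the coarse operators must shrink quickly enough. Napov and Notay [15] guarantee the first for diagonally dominant M-matrices, but not the second. The underlying question is whether a multilevel method can solve *every* symmetric diagonally dominant (SDD) system in linear time; see [1, §2.2].

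**Previous bounds.** Consider SDD systems with $n$ unknowns and $m$ nonzeros. Spielman and Teng [18] obtained time $m\log^{O(1)}n$ per digit of accuracy. Up to factors of $\log\log n$, this was improved to $m\log n$ by Koutis, Miller and Peng [13], and to $m\sqrt{\log n}$ by Cohen et al. [4]. The best bound I know of is due to Jambulapati and Sidford [7], who achieve guarantee (1) below in expected time
$$O\big(m(\log\log n)^{6+2\sqrt{10}+\chi}\log(1/\varepsilon)\big)\qquad\text{for any }\chi>0 .$$
Linear time was known for planar graphs [12], for $m\ge n\log^{c}n$ with $c$ large enough [11], and after superlinear preprocessing [14].

**Theorem 1.** There is a randomized algorithm that, given an SDD matrix $S$ with $m$ nonzeros and no zero row, a vector $b$ in its range, and $0<\varepsilon\le 1/2$, runs in worst-case time $O(m\log(1/\varepsilon))$ and returns $x$ with
$$\mathbb E\,\|x-S^+b\|_S^2\le\varepsilon\,\|S^+b\|_S^2. \tag{1}$$

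By Markov's inequality, relative error $\varepsilon$ is reached with probability $1-\delta$ in time $O(m\log\frac1{\varepsilon\delta})$. Theorem 1 follows from an AMLI theorem that needs neither of the two hypotheses above.

**Theorem 2.** Let $L$ be the Laplacian of a connected weighted graph with $n\ge2$ vertices and $m$ edges, with one vertex grounded. In expected time $O(m)$ one can build a random hierarchy. It determines a positive definite matrix $B$ and a randomized cycle $\mathcal C$ with the following properties.

- **(a)** $L\preceq B$ always, and $\mathbb E B\preceq 2L$.
- **(b)** Given the hierarchy, $\mathbb E\,\mathcal C(r)=B^{-1}r$ and $\mathbb E\|\mathcal C(r)-B^{-1}r\|_B^2\le\|r\|_{B^{-1}}^2$ for every $r$.
- **(c)** The cost of one cycle is bounded by a number that depends only on the hierarchy and has mean $O(n)$.

**Model and scope.** As in [4], real arithmetic is exact. We charge unit cost for $+,-,\times,\div$ and comparisons of reals, for standard operations on words of $\Theta(\log m)$ bits, and for drawing a uniform random index or a uniform real in $[0,1]$. Reals are never rounded to integers.

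The implied constant is absolute but enormous, and no claim is made about practical speed or floating-point stability. The hierarchy is redrawn in each outer iteration. So we do not produce the single, spectrally equivalent preconditioner requested in [1, §2.2].

**Approach.** The main obstacle is that coarsening removes vertices but need not remove edges. We let the coarse graphs stay dense and apply them by sampling. Sampling normally requires upper bounds on effective resistances, which are themselves expensive to obtain.

We avoid such bounds by solving with $A+\eta M$ in place of the coarse operator $A$, where $M$ is the preconditioner on that level. Sampling errors then matter only in the norm of $M^{-1}$, and the hierarchy itself certifies the resistances in $M$. The added terms $\eta M$ are small in expectation, which turns out to suffice.

Several ideas are borrowed. Preconditioning in expectation comes from [4]. The clustering rule in §3 adapts that of Baswana and Sen [3]. Building it on a sample and then checking all edges follows Karger, Klein and Tarjan [8]. Section 4 is a simple variant of the vertex elimination of Kyng, Lee, Peng, Sachdeva and Spielman [14].

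## 2. Conventions and tools

Graphs have positive weights and may have parallel edges. We identify a graph $G$ with its Laplacian and with the form $G(x)=\sum_{e=uv}w_e(x_u-x_v)^2$. We write $|G|$ for its number of edges, and $\|x\|_M^2=M(x)=x^TMx$. A form on $\mathbb R^U$ is also regarded as a form on $\mathbb R^V$ for $V\supseteq U$. *Grounding* a vertex $g$ means restricting to vectors with $x_g=0$.

Fix the absolute constants
$$\eta=\tfrac1{100},\qquad h=\tfrac1{400},\qquad T=\tfrac{8}{h\eta},\qquad R=2T,\qquad k=18R .$$
Constants in $O(\cdot)$ may depend on them. We use three published results.

- **Small sets** [17]. On a RAM with $w$-bit words, a set of $w^{O(1)}$ integers can be maintained with insertion, deletion and predecessor queries in $O(1)$ time each.
- **Path maxima** [10, 9, 6]. Given a rooted forest with real values on its nodes and a list of descendant-to-ancestor paths, the maxima on all these paths can be found in time linear in the number of nodes and paths.
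- **Alias sampling** [19]. After linear-time preprocessing, a finite distribution can be sampled in $O(1)$ time.

## 3. A contraction chain in linear time

In the next proposition each step shrinks the vertex set by a factor of about $k$, while the energy grows by a factor independent of $k$.

**Proposition 3.** Let $Y$ be a loopless graph with $m$ edges on a set $U_0$ of $n$ vertices. There are random sets $U_0\supseteq U_1\supseteq\cdots$, eventually empty, and graphs $G_s,H_s$ on $U_s$, with $G_0=Y$ and $H_s$ loopless, such that:

- **(C1)** $\mathbb E|U_s|\le(2/k)^sn$ and $\mathbb E|H_s|\le4k(4/k)^sn$.
- **(C2)** $G_s\preceq3(H_s+G_{s+1})$ always. Also $\mathbb EH_s\preceq5\,\mathbb EG_s$ and $\mathbb EG_{s+1}\preceq15\,\mathbb EG_s$.
- **(C3)** Fix the chain and put $\Sigma=\sum_tR^t|H_t|$. In time $O((s+1)(1+\Sigma R^{-s}))$ one can draw a graph $\widehat G_s$ on $U_s$ with mean $G_s$ such that
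$$\mathbb E\|(\widehat G_s-G_s)x\|_{M^{-1}}^2\le G_s(x)$$
for all $x$ and every positive definite form $M\succeq\frac12\sum_{t\ge s}R^{s-t}H_t$. The form $M$ may be grounded and may live on a larger vertex set.

The sets $U_s$, the graphs $H_s$ and the sampler are computed in expected time $O(n+m)$. The graphs $G_s$ are not written down.

### 3.1 Construction

We build a forest whose nodes of height $s$ are copies of the elements of $U_s$. A node $a$ of height $s$ receives a list $N(a)\subseteq U_s$ containing $a$ and a time $\tau(a)\in[0,\infty]$. If $\tau(a)<\infty$, it also receives a parent in $U_{s+1}$. For $u\in U_0$, let $u_s$ be its ancestor of height $s$, when this exists.

Every edge of $Y$ is *alive* at height $0$. An edge $e=uv$ that is alive at height $s$ is regarded as joining $u_s$ and $v_s$. It *retires* at height $s$ if

- **(L)** $v_s\in N(u_s)$ or $u_s\in N(v_s)$; or, failing that,
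- **(W)** $w_e\max\{\tau(u_s),\tau(v_s)\}\ge1$.

Otherwise it is alive at height $s+1$. Both parents then exist, because (W) fails. Let $d(e)$ be the height at which $e$ retires, and put
$$G_s(x)=\sum_{e=uv:\ d(e)\ge s}w_e(x_{u_s}-x_{v_s})^2 .$$

Let $s^*$ be the least $s\ge0$ with $2^s\ge m$. At a height $s<s^*$, put $p=2^{-s-1}$ and do the following with fresh randomness.

1. Each $a\in U_s$ is a *center* independently with probability $1/k$. A center has $N(a)=\{a\}$ and $\tau(a)=0$, and is its own parent.
2. Each alive edge $e$ is sampled independently with probability $p$. If sampled, it *rings* at an independent uniform time in $[0,1/w_e]$.
3. Each non-center $a$ starts with $N(a)=\{a\}$ and lets time run. When an edge from $a$ to some $b\notin N(a)$ rings, $b$ is added to $N(a)$. If $b$ is a center, $a$ stops and takes $b$ as its parent. Otherwise, if $k^2$ vertices have now been added, $a$ stops and is its own parent. The stopping time is $\tau(a)$, with $\tau(a)=\infty$ if $a$ never stops.

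The set $U_{s+1}$ consists of the vertices that are their own parents. At height $s^*$ we set $N(a)=\{a\}$ and $\tau(a)=\infty$ for all $a$. Then all remaining edges retire and $U_{s^*+1}=\emptyset$.

For a node $a$ of height $s$, let $c(a)$ be the total weight of the edges at $a$ that are still alive at height $s+1$. The graph $H_s$ has three kinds of edges:

- for each pair of distinct vertices between which edges retire by (L) at height $s$, one edge carrying their total weight;
- for each edge $e=uv$ retiring by (W) at height $s$, an edge $u_sv_s$ of weight $w_e$;
- for each node $a$ with $c(a)>0$ that is not its own parent, a *star edge* of weight $c(a)$ from $a$ to its parent.

Let $H_s^\star$ be the graph of star edges.

### 3.2 Proof of (C1) and (C2)

Fix $s<s^*$ and condition on all lower heights. Fix $a\in U_s$ and condition on its not being a center. For $b\ne a$, let $w_{ab}$ be the total weight of the alive edges between $a$ and $b$.

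**Lemma 4.**

1. $\mathbb E|N(a)\setminus\{a\}|\le k$.
2. The expected number of alive edges $e$ from $a$ to vertices outside $N(a)$ with $w_e\tau(a)\ge1$ is at most $k/p$.
3. For $b\neq a$, $\ \mathbb E\big[c(a)\mathbf 1\{b\text{ is the parent of }a\}\big]\le2w_{ab}$.

*Proof.* Edge $e$ has not rung by time $t$ with probability $1-p\min(1,w_et)$. Its hazard rate is therefore
$$\lambda_e(t)=\frac{pw_e}{1-pw_et}\in[pw_e,\,2pw_e]\qquad(t<1/w_e),$$
and zero afterwards. The first ring between $a$ and $b$ has hazard rate $\lambda_b=\sum_e\lambda_e\le2pw_{ab}$, the sum being over the edges between them. These first rings are independent for different $b$.

Let $\chi_b(t)$ indicate that, by time $t$, the node $a$ has neither stopped nor added $b$. Put
$$\Lambda(t)=\sum_{b\ne a}\chi_b(t)\lambda_b(t),\qquad 
\ell(t)=\sum_{b\ne a}\chi_b(t)\sum_{\substack{e\text{ between }a,b\\ w_et<1}}w_e .$$
Then $p\,\ell(t)\le\Lambda(t)$.

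Until $b$ is added, the process does not depend on whether $b$ is a center. Integrating over the time of the first ring to $b$ gives
$$\Pr[b\in N(a)]=\mathbb E\!\int_0^\infty\!\chi_b\lambda_b\,dt,\qquad \Pr[b\text{ is the parent}]=\tfrac1k\Pr[b\in N(a)].$$
There is at most one parent, so $\mathbb E\int\Lambda=\mathbb E|N(a)\setminus\{a\}|\le k$. This is part 1.

An edge counted in part 2 contributes $\int_0^{1/w_e}\lambda_e\ge p$ to $\int\Lambda$. This gives part 2.

By rules (L) and (W), $c(a)$ is at most the value of $\ell$ just before $\tau(a)$. The same integration therefore bounds the expectation in part 3 by
$$\frac1k\,\mathbb E\!\int\chi_b\lambda_b\,\ell\,dt\ \le\ \frac{2pw_{ab}}k\cdot\frac1p\,\mathbb E\!\int\Lambda\,dt\ \le\ 2w_{ab}.\qquad\square$$

By part 1 and Markov's inequality, a non-center is its own parent with probability at most $1/k$. So each vertex of $U_s$ enters $U_{s+1}$ with probability at most $2/k$. By parts 1 and 2, the conditional mean of $|H_s|$ is at most
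$$(k+k2^{s+1}+1)|U_s|\le4k2^s|U_s|.$$
At height $s^*$ we have $|H_{s^*}|\le2^{s^*}|U_{s^*}|$ directly. This proves (C1).

For an edge that is alive at height $s+1$, apply $(\alpha+\beta+\gamma)^2\le3(\alpha^2+\beta^2+\gamma^2)$ along $u_s,u_{s+1},v_{s+1},v_s$, and also along $u_{s+1},u_s,v_s,v_{s+1}$. Summing over edges gives the first two of the inequalities
$$G_s\preceq3(H_s+G_{s+1}),\qquad G_{s+1}\preceq3(H_s^\star+G_s),\qquad H_s\preceq H_s^\star+G_s ,$$
and the third is immediate. Part 3, used at both ends of each pair, shows that the conditional mean of $H_s^\star$ is at most $4G_s$. At height $s^*$ there are no star edges. This proves (C2).

### 3.3 Proof of (C3)

Say that an edge $e=uv$ of $Y$ *uses* the star edges of $u_t$ and $v_t$ for $t<d(e)$, and the edge of $H_{d(e)}$ into which it retires, whenever these exist. The weight $w_f$ of an edge $f$ of $H_t$ is the total weight of the edges that use it. Write $t(f)=t$ and put
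$$\sigma_e=\sum_{f\text{ used by }e}R^{t(f)}\frac{w_e}{w_f}.\qquad\text{Then }\sigma_e>0\text{ and }\sum_e\sigma_e=\Sigma .$$

Let $d(e)\ge s$, and define $\beta_e$ by $\beta_e^Tx=x_{u_s}-x_{v_s}$. The edges of height at least $s$ used by $e$ form a walk from $u_s$ to $v_s$. By Cauchy–Schwarz,
$$w_e(\beta_e^Tx)^2\le R^{-s}\sigma_e\sum_{t\ge s}R^{s-t}H_t(x)\le2R^{-s}\sigma_e\,M(x).$$
Hence $w_e\beta_e^TM^{-1}\beta_e\le2R^{-s}\sigma_e$.

If $Y$ has no edges, put $\widehat G_s=0$. Otherwise draw $q=\lceil2\Sigma R^{-s}\rceil$ independent edges of $Y$ with probabilities $\sigma_e/\Sigma$. Let $\widehat G_s$ be the average of the terms $(\Sigma/\sigma_e)w_e\beta_e\beta_e^T$, where a term is zero if $d(e)<s$. Each term takes $O(s+1)$ time to find. The mean is $G_s$, and
$$\mathbb E\|(\widehat G_s-G_s)x\|^2_{M^{-1}}\le\frac1q\sum_{d(e)\ge s}\frac{\Sigma}{\sigma_e}w_e^2(\beta_e^Tx)^2\,\beta_e^TM^{-1}\beta_e\le\frac{2\Sigma R^{-s}}qG_s(x)\le G_s(x).$$

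### 3.4 Running time

**The forest.** At height $s$, sample from *all* edges of $Y$ with probability $p$. Each geometric gap between sampled indices is generated from one uniform real, by doubling and binary search, in expected time $O(s+1)$. Follow each sampled edge up the forest to see whether it is alive. This takes $O(s+1)$ time, since lists have at most $k^2+1$ entries.

Step 3 needs at most $k^2$ scans of the sampled edges at each node. Height $s$ thus costs $O(|U_s|+(s+1)(1+2^{-s}m))$ in expectation. The sum over $s\le s^*$ is $O(n+m)$.

**Rule (L) for all edges.** Let $d'(e)$ be the least $s$ for which $u_s$ and $v_s$ exist and satisfy (L), or $\infty$ if there is none. Number the leaves in depth-first order, so that the leaves below any node form an interval.

Traverse the forest depth first. On entering a node $a$, paint the interval of each $b\in N(a)$ with the label $(a,b)$. On leaving $a$, undo these changes. Store the painting as a partition into labelled segments, indexed by their left endpoints.

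Intervals painted earlier belong to higher nodes or to other nodes of the same height. Each new interval therefore lies inside one segment, which it splits into at most three. There are $O(s^*+1)$ segments at any time, so by the result on small sets every update and lookup takes $O(1)$ time.

When the traversal is at the leaf $u$, the label on a leaf $v$ is $(u_s,v_s)$ for the least $s$ with $v_s\in N(u_s)$, if there is one. One lookup from each end of each edge therefore gives $d'(e)$ and the two ancestors at that height.

**Rule (W) for all edges.** If $0<d'(e)<\infty$, two path-maximum queries on $\tau$ decide whether (W) applies below height $d'(e)$. If it does not, or if $d'(e)=0$, then $d(e)=d'(e)$.

Every other edge retires by (W), and we follow it up the forest in time $O(d(e)+1)$. Each such edge has its own edge in $H_{d(e)}$. The total cost is thus $O(\sum_s(s+1)|H_s|)$, which has mean $O(n)$ by (C1).

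**Weights.** An edge retiring by (L) adds its weight to the corresponding list entry. To find the numbers $c(a)$, place $+w_e$ at the leaves $u,v$ and $-w_e$ at the nodes $u_{d(e)},v_{d(e)}$, and take subtree sums. Next, tabulate the sums of $R^{t(f)}/w_f$ over the star edges between each node and its root. Each $\sigma_e$ is obtained from differences of these sums in $O(1)$ time. Finally, build the alias table. This proves Proposition 3. $\square$

## 4. Eliminating vertices from an explicit graph

The next step may multiply the number of edges by a very large constant. This will be harmless, because (C1) does not depend on the number of edges.

**Proposition 5.** Let $X$ be a loopless graph on $V$, let $P\subseteq V$ meet every component of $X$, and let $\mu=|V|+|X|$. In deterministic time $O(\mu)$ one can compute

- a set $C$ with $P\subseteq C\subseteq V$ and $|C|\le|P|+\mu/k^2$,
- a simple graph $Y$ on $C$ with $O(\mu)$ edges, and
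- operators $Z\succeq0$ on $\mathbb R^V$ and $Q:\mathbb R^C\to\mathbb R^V$, where $Z,Q,Q^T$ can be applied in time $O(\mu)$,

such that, for some form $F\succeq0$ on $\mathbb R^V$:

- **(E1)** $\frac12X\preceq F+Y\preceq2X$.
- **(E2)** $(Qy)_C=y$ and $F(Qy)=0$ for all $y$. For every positive definite form $B$ on $\mathbb R^C$, the form $F+B$ is positive definite and $(F+B)^{-1}=Z+QB^{-1}Q^T$. The same holds with a vertex of $P$ grounded.

*Proof.* We work in rounds, for as long as the number $u$ of vertices outside $P$ exceeds $\mu/k^2$. Each round removes at least $u/4$ of them, so there are at most $r_0=\lceil\log_{4/3}k^2\rceil$ rounds.

We show that one round takes $O(\mu)$ time, satisfies (E2), and satisfies (E1) with $2^{1/r_0}$ in place of $2$. This suffices, because rounds compose by
$$F=F_1+F_2,\qquad Q=Q_1Q_2,\qquad Z=Z_1+Q_1Z_2Q_1^T.$$

*The eliminated set.* Let the current graph, again called $X$, have at most $c\mu$ edges, where $c$ depends only on the round number. Put $\Delta=4ck^2$. At least $u/2$ vertices outside $P$ have at most $\Delta$ incident edges. Each of these candidates $v$ marks its heaviest edge $v\pi(v)$, with ties broken by edge index.

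The marked edges form a forest. Two-color it, let $\Omega$ be the larger color class of candidates, and let $C$ consist of all other vertices. Then $|\Omega|\ge u/4$ and $\pi(\Omega)\subseteq C$.

Let $D$ be the diagonal of $X_{\Omega\Omega}$, and put
$$E=-X_{\Omega C},\qquad W=I-\tfrac12D^{-1}X_{\Omega\Omega},\qquad\rho=1-\tfrac1{2\Delta}.$$
The matrix $W$ describes the lazy random walk killed on $C$. It is nonnegative, has row sums at most $\rho$, and is self-adjoint for the $D$-inner product. Since $X_{\Omega\Omega}\preceq2D$, its spectrum lies in $[0,\rho]$. Thus $X_{\Omega\Omega}^{-1}=\frac12\sum_{t\ge0}W^tD^{-1}$.

Let $Q_*=X_{\Omega\Omega}^{-1}E$ be the harmonic extension, and let $S=X_{CC}-E^TQ_*$ be the Schur complement, which is a Laplacian. With $y=x_C$,
$$X(x)=\|x_\Omega-Q_*y\|_{X_{\Omega\Omega}}^2+S(y). \tag{2}$$

*The operators.* Let $(\Pi y)_v=y_{\pi(v)}$. For an integer $r$ chosen below, define
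$$Z=\tfrac12\sum_{t<r}W^tD^{-1},\qquad\widetilde Q=ZE+W^r\Pi,\qquad Qy=(\widetilde Qy,\ y),\qquad F(x)=\|x_\Omega-\widetilde Qx_C\|^2_{Z^{-1}} .$$
In the coordinates $(x_\Omega-\widetilde Qx_C,\ x_C)$ the form $F+B$ is block diagonal. This gives (E2), with $Z$ extended by zero.

Let $Y$ give each pair $a\ne b$ in $C$ the weight $-X_{ab}+(E^TZE)_{ab}$. The rows of $W$ and $E$ have at most $\Delta+1$ nonzeros. For constant $r$, all these objects therefore have size $O(\mu)$ and are computed in that time. Parallel edges are merged by radix sort.

*Accuracy.* First, $Z=(I-W^r)X_{\Omega\Omega}^{-1}$, so
$$X_{\Omega\Omega}\preceq Z^{-1}\preceq(1-\rho^r)^{-1}X_{\Omega\Omega}. \tag{3}$$

Second, let $z=(Q_*y,y)$, so that $X(z)=S(y)$. Since $D_{vv}$ is at most $\Delta$ times the weight of the edge marked by $v$, we have $\|(\Pi-Q_*)y\|_D^2\le\Delta X(z)$. As $\widetilde Q-Q_*=W^r(\Pi-Q_*)$, it follows that
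$$\|(\widetilde Q-Q_*)y\|_{X_{\Omega\Omega}}^2\le2\Delta\rho^{2r}S(y). \tag{4}$$

Third, $S-Y$ is the Laplacian with weights $\sum_{t\ge r}\frac12(E^TW^tD^{-1}E)_{ab}$. The $t$-th term is a weighted sum over lazy walks of $t+2$ steps from $a$ to $b$ with all interior vertices in $\Omega$. Along each walk, bound $(y_a-y_b)^2$ by $t+2$ times the sum of the squared increments of $z$.

Fix a position in the walk and an ordered pair $v\ne v'$. By reversibility, the total weight of the walks that step from $v$ to $v'$ at that position equals $-X_{vv'}$ times two probabilities. These are the probabilities that lazy walks from $v$ and $v'$ first reach $C$ at prescribed times $l$ and $l'$, where $l+l'=t+1$. Their product is at most $\rho^{l-1}\rho^{l'-1}=\rho^{t-1}$. Summing over pairs and over the $t+2$ positions gives
$$0\le S(y)-Y(y)\le\sum_{t\ge r}(t+2)^2\rho^{t-1}\,S(y). \tag{5}$$

The relative errors in (3)–(5) depend only on $\Delta$ and $r$, and tend to zero as $r\to\infty$. By (2) and the triangle inequality, a large enough constant $r$ puts $F+Y$ within a factor $2^{1/r_0}$ of $X$.

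Finally, $S$ is positive definite on the vectors that vanish on $P$, and by (5) so is $Y$. Hence $P$ meets every component of $Y$, and the next round can begin. $\square$

## 5. The hierarchy

Let $L$ be as in Theorem 2, with parallel edges merged, and let $g$ be the grounded vertex. From now on all forms are grounded at $g$. Let $V_0$ be the vertex set and $Y_0=L$. For $j=0,1,\dots$, until the first index $J$ with $V_J=\{g\}$, do the following.

1. Apply Proposition 3 to $Y_j$ on $V_j$, with fresh randomness. Call the resulting chain $(U_{j,s},G_{j,s},H_{j,s})_{s\ge0}$.
2. Combine the chains started so far:
$$A_j=\sum_{i\le j}G_{i,j-i},\quad X_j=\sum_{i\le j}H_{i,j-i},\quad A_j'=\sum_{i\le j}G_{i,j+1-i},\quad P_j=\{g\}\cup\bigcup_{i\le j}U_{i,j+1-i}.$$
Only $X_j$ and $P_j$ are written down.
3. Apply Proposition 5 to $X_j$ on $V_j$ with $P=P_j$. This gives $V_{j+1}=C$, a graph $Y_{j+1}$, and $F_j,Z_j,Q_j$.

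By induction $A_j$ and $X_j$ live on $V_j$, and $A_j'$ lives on $P_j\subseteq V_{j+1}$. Also $A_0=L$ and $A_{j+1}=A_j'+Y_{j+1}$. By (C2) and (E1),
$$A_j\preceq3(X_j+A_j')\preceq6(F_j+A_{j+1}). \tag{6}$$

We check that step 3 is legitimate. Suppose $A_j$ is positive definite, as $A_0$ is. The first inequality in (6), applied to indicator vectors, shows that every component of $X_j$ meets $P_j$. Then (6) at $x=Q_jy$ shows that $A_{j+1}$ is positive definite too.

For $j\ge J$, take chain $j$ to be empty and $F_j=Y_{j+1}=0$. Then $A_j=X_j=0$, since they are supported on $\{g\}$. Put $n_j=|V_j|$ for $j<J$, and $n_j=0$ otherwise. Let $\Sigma_j$ be the quantity in (C3) for chain $j$.

**Lemma 6.**

1. $\mathbb EA_j\preceq25^jL$ and $\mathbb EF_j\preceq10\cdot25^jL$.
2. The means of $n_j$, $|X_j|$ and $\Sigma_j$ are $O(R^{-j}n)$. In particular, $J$ is finite almost surely.
3. The hierarchy is built in expected time $O(m)$.

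*Proof.* Apply (C2) to each chain, conditionally on its input. This gives $\mathbb EX_j\preceq5\,\mathbb EA_j$ and $\mathbb EA_j'\preceq15\,\mathbb EA_j$. Since $F_j+Y_{j+1}\preceq2X_j$, we get $\mathbb EF_j\preceq10\,\mathbb EA_j$ and $\mathbb EA_{j+1}\preceq25\,\mathbb EA_j$. This is part 1.

For $j<J$ we have $n_{j+1}\le2(|V_{j+1}|-1)$. So, for all $j$,
$$n_{j+1}\le2\sum_{i\le j}|U_{i,j+1-i}|+\frac{2(n_j+|X_j|)}{k^2}.$$
Write $\nu_j=\mathbb En_j$. By (C1),
$$\nu_{j+1}\le\frac{14}k\sum_{i\le j}(4/k)^{j-i}\nu_i .$$
Since $14\sum_{i\le j}4^{j-i}18^i\le18^{j+1}$, induction gives $\nu_j\le(18/k)^jn=R^{-j}n$. Using (C1) again, with $4R/k=2/9$, both $\mathbb E|X_j|$ and $\mathbb E\Sigma_j$ are at most $6kR^{-j}n$. This is part 2.

Level $j<J$ is built in expected time $O(j+n_j+|Y_j|+|X_j|)$. Moreover $|Y_{j+1}|=O(n_j+|X_j|)$ and $\Pr[j<J]\le\nu_j$. Summing over $j$ gives part 3. $\square$

## 6. The cycle: proof of Theorem 2

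Fix the hierarchy. On level $J$ the grounded space is $\{0\}$, and we set $\mathcal C_J=0$ and $B_J=M_J=0$. For $j<J$ the cycle is as follows.

> **Cycle $\mathcal C_j(b)$.** Set $x_0=0$. For $t=0,\dots,T-1$:
>
> 1. Draw $\widehat A=\sum_{i\le j}\widehat G_{i,j-i}$ using (C3), and set $z_t=b-\widehat Ax_t$.
> 2. Set $y_t=Z_jz_t+Q_j\,\mathcal C_{j+1}(Q_j^Tz_t)$.
> 3. Set $x_{t+1}=(1-h\eta)x_t+hy_t$.
>
> Return $\bar x=\frac1T\sum_{t<T}x_t$.

All draws and recursive calls use fresh randomness. For the analysis, let $\psi(\lambda)=\frac1T\sum_{t<T}(1-h\lambda)^t$ and define
$$M_j=F_j+B_{j+1},\qquad K_j=A_j+\eta M_j,\qquad B_j^{-1}=\big(I-\psi(M_j^{-1}K_j)\big)K_j^{-1}.$$
The last formula is the usual AMLI recursion, applied to the regularized operator $K_j$ with a fixed polynomial.

**Lemma 7.** For every $j<J$, the matrix $B_j$ is well defined and symmetric positive definite, and:

1. $M_j\succeq\frac12\sum_{t\ge0}\eta^tX_{j+t}$.
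2. $K_j\preceq B_j\preceq\frac87K_j$.
3. $\mathbb E\,\mathcal C_j(b)=B_j^{-1}b$ and $\mathbb E\|\mathcal C_j(b)-B_j^{-1}b\|_{B_j}^2\le\|b\|^2_{B_j^{-1}}$.

*Proof.* We use downward induction; everything is trivial on level $J$. Drop the subscript $j$ from $A,M,K,Z,Q$. By (E2), $M$ is positive definite and $M^{-1}=Z+QB_{j+1}^{-1}Q^T$. By induction,
$$M\succeq F_j+A_{j+1}+\eta M_{j+1}.$$
Since $F_j+A_{j+1}\succeq F_j+Y_{j+1}\succeq\frac12X_j$, part 1 follows. By (6) we also have $A\preceq6M$, and hence $\eta M\preceq K\preceq7M$.

For $\lambda\in[\eta,7]$ we have $0\le\psi(\lambda)\le1/(h\lambda T)\le\frac18$. Diagonalizing $K$ and $M$ simultaneously shows that $B_j$ is well defined and proves part 2.

For part 3, put $x^*=K^{-1}b$, $e_t=x_t-x^*$ and $\xi_t=y_t-M^{-1}(b-Ax_t)$. Then
$$e_{t+1}=(I-hM^{-1}K)e_t+h\xi_t. \tag{7}$$
The noise has two parts:
$$\xi_t=M^{-1}(A-\widehat A)x_t+Q\delta_t,\qquad\delta_t=\mathcal C_{j+1}(Q^Tz_t)-B_{j+1}^{-1}Q^Tz_t .$$

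Condition on $x_t$. By part 1 and $\eta\ge1/R$, the form $M$ satisfies the hypothesis of (C3) for each chain $i\le j$ at height $j-i$. The draws are independent, so
$$\mathbb E\widehat A=A,\qquad\mathbb E\|(\widehat A-A)x_t\|^2_{M^{-1}}\le A(x_t).$$
Given $\widehat A$ as well, $\delta_t$ has mean zero by induction. By (E2) and induction,
$$\mathbb E\|Q\delta_t\|_M^2=\mathbb E\|\delta_t\|_{B_{j+1}}^2\le\|Q^Tz_t\|^2_{B_{j+1}^{-1}}\le\|z_t\|^2_{M^{-1}}.$$
Thus, given $x_t$, the noise $\xi_t$ has mean zero and its two parts are uncorrelated. Using $A\preceq6M$ and $A\preceq K\preceq7M$, we obtain
$$\begin{aligned}\mathbb E\|\xi_t\|_M^2&\le\|b-Ax_t\|_{M^{-1}}^2+2A(x_t)\\&\le14\|x^*\|_K^2+14\|x_t\|_K^2\\&\le42\|x^*\|_K^2+28\|e_t\|_K^2 .\end{aligned}$$

Also $\|(I-hM^{-1}K)e\|_M^2\le\|e\|_M^2-(2h-7h^2)\|e\|_K^2$. Since $35h\le1$, taking full expectations in (7) gives
$$\mathbb E\|e_{t+1}\|_M^2\le\mathbb E\|e_t\|_M^2-h\,\mathbb E\|e_t\|_K^2+42h^2\|x^*\|_K^2 .$$
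Sum over $t<T$, and use convexity and $\|e_0\|_M^2\le\eta^{-1}\|x^*\|_K^2$. This yields
$$\mathbb E\|\bar x-x^*\|_K^2\le\Big(\frac1{h\eta T}+42h\Big)\|x^*\|_K^2\le\tfrac14\|b\|_{K^{-1}}^2 .$$

By (7), $\mathbb E\bar x=(I-\psi(M^{-1}K))x^*=B_j^{-1}b$. The mean minimizes the expected squared distance, so part 2 gives
$$\mathbb E\|\bar x-B_j^{-1}b\|_{B_j}^2\le\big(\tfrac87\big)^2\cdot\tfrac14\,\|b\|_{B_j^{-1}}^2\le\|b\|_{B_j^{-1}}^2.\qquad\square$$

**Proof of Theorem 2.** Take $B=B_0$ and $\mathcal C=\mathcal C_0$. The setup time is Lemma 6(3), and (b) is Lemma 7(3).

For (a), Lemma 7(2) gives $B_0\succeq A_0=L$ and $B_j\preceq\frac87(A_j+\eta F_j+\eta B_{j+1})$. Unroll this recursion and apply Lemma 6(1):
$$\mathbb EB_0\preceq\frac87(1+10\eta)\sum_{j\ge0}\Big(\frac87\cdot25\eta\Big)^jL=\frac87\cdot\frac{11}{10}\cdot\frac75\,L\preceq2L .$$

For (c), number the vertices so that each $V_j$ is an initial segment. Apart from its recursive call, one step on level $j<J$ costs
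$$O\Big(n_j+|X_j|+(j+1)\sum_{i\le j}\big(1+\Sigma_iR^{i-j}\big)\Big).$$
This bound depends only on the hierarchy. Counting it as zero for $j\ge J$, its mean is $O((j+1)^2R^{-j}n)$ by Lemma 6(2). One cycle makes $T^{j+1}$ steps on level $j$. As $R=2T$, the total has mean $O\big(n\sum_j(j+1)^22^{-j}\big)=O(n)$. $\square$

## 7. Proof of Theorem 1

**Grounded Laplacians.** To solve $Lx=b$, start from $x=0$ and repeat the following step.

> Build a fresh hierarchy. If the setup runs longer than $c_0m$, or if the bound on the cost of its cycle exceeds $c_0m$, abandon it and leave $x$ unchanged. Otherwise replace $x$ by $x+\frac12\mathcal C(b-Lx)$.

Each step takes $O(m)$ time in the worst case. By Markov's inequality, we can fix the absolute constant $c_0$ so that the event $\mathcal G$ that the hierarchy is kept has probability at least $\frac12$.

Let $e=L^{-1}b-x$ be the current error, let $r=Le$, and let $e'$ be the next error. Fix a hierarchy in $\mathcal G$. By Theorem 2(a) and (b),
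$$\mathbb E\|\mathcal C(r)\|_L^2\le\mathbb E\|\mathcal C(r)\|_B^2\le2\,r^TB^{-1}r.$$
Hence
$$\mathbb E\|e'\|_L^2=\|e\|_L^2-r^TB^{-1}r+\tfrac14\mathbb E\|\mathcal C(r)\|_L^2\le\|e\|_L^2-\tfrac12r^TB^{-1}r .$$

Now average over the hierarchy, which is independent of $e$. For every $z$ we have $r^TB^{-1}r\ge2r^Tz-z^TBz$. Taking $z=e/4$ and using $\mathbb EB\preceq2L$,
$$\mathbb E\big[\mathbf 1_{\mathcal G}\,r^TB^{-1}r\big]\ge\tfrac12\Pr[\mathcal G]\,\|e\|_L^2-\tfrac1{16}\,e^T(\mathbb EB)e\ge\tfrac18\|e\|_L^2 .$$
Each step therefore multiplies the expected squared error by at most $\frac{15}{16}$. After $\lceil16\ln(1/\varepsilon)\rceil$ steps, (1) holds for $L$.

**General Laplacians.** Ground one vertex in each component and solve the components separately. Adding a constant on a component does not change the energy, so (1) holds.

**SDD matrices.** We use Gremban's reduction [5]. Create vertices $i^+$ and $i^-$ for each row $i$, and add the following edges:

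- for $i<j$ with $S_{ij}<0$, the edges $i^+j^+$ and $i^-j^-$, of weight $|S_{ij}|$;
- for $i<j$ with $S_{ij}>0$, the edges $i^+j^-$ and $i^-j^+$, of weight $S_{ij}$;
- for each $i$, the edge $i^+i^-$ of weight $\frac12\big(S_{ii}-\sum_{j\ne i}|S_{ij}|\big)$, if this is positive.

The Laplacian $L$ of this graph has $O(m)$ nonzeros and maps $(x,-x)$ to $(Sx,-Sx)$. So $z^*=(S^+b,-S^+b)$ solves $Lz=(b,-b)$, and $\|z^*\|_L^2=2\|S^+b\|_S^2$.

Given an approximate solution $z=(z^+,z^-)$, return $x=\frac12(z^+-z^-)$. Vectors of the forms $(y,y)$ and $(x,-x)$ are $L$-orthogonal, so $2\|x-S^+b\|_S^2\le\|z-z^*\|_L^2$. Thus (1) for $L$ implies (1) for $S$. $\square$
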